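# Covariant Wigner functions and the semiclassical derivation of the Vlasov–Maxwell system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-dimensional Vlasov–Maxwell system as the semiclassical limit of fermionic mixed states coupled to their own electromagnetic field. The charges are point-like, the limit is global in time, and the data need only have bounded mass and energy. The result covers the Maxwell–Schrödinger system, the Maxwell–Pauli system, and the spinless relativistic system, whose limit is the relativistic Vlasov–Maxwell system. Subsequences converge to weak solutions of DiPerna–Lions type. If the data approximate those of a classical solution, the whole family converges strongly for as long as that solution exists. The proof uses the Wigner function defined by parallel transport to the midpoint, for which we establish a velocity averaging theorem that needs only square-integrable curvature.

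**Keywords:** Wigner function, Moyal equation, semiclassical limit, Vlasov–Maxwell system, velocity averaging.

**MSC 2020:** Primary: 35Q83, 81Q20; Secondary: 35Q61, 81S30.

## 1 Introduction

In classical physics, a collisionless gas of charged particles is described by a phase space density that solves the Vlasov–Maxwell system. In quantum mean-field theory, the same gas is described by a density operator whose charge and current are the sources in Maxwell's equations. The correspondence principle predicts that the second description reduces to the first as $\hbar\to0$.

For electrostatic interactions, this was proved in 1993 by Lions–Paul [LP93] and Markowich–Mauser [MM93]. They showed that Wigner functions of mixed states converge, globally in time, to weak solutions of the Vlasov–Poisson system. Relativistic dispersion was treated in [AMS08], spin and an external magnetic field in [Möl23], and strong convergence to regular solutions in [LS23a]. The weak convergence arguments rely on the Poisson equation, which makes the self-consistent force compact.

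Maxwell's equations have no such smoothing effect. The energy bounds the fields only in $L^2$, so the Lorentz force term is a product of two weakly convergent sequences. At the classical level, DiPerna–Lions [DL89] overcame this difficulty with the velocity averaging of [GLPS88]. To our knowledge, the corresponding semiclassical limit, that is, the Lions–Paul theorem with a self-consistent electromagnetic field, has remained open.

The closest result we know is due to Leopold–Saffirio [LS23b]. They derive the non-relativistic Vlasov–Maxwell system with a rate, for regular solutions and for charges smeared by a fixed form factor. Salvi [Sal] treats a monokinetic regime, in which the limit is a fluid equation. Golse–Möller [GM25] study velocity averaging for the Wigner equation with a given scalar potential.

Our starting point is the covariant Weyl calculus on vector bundles of Andersson–Moser–Oancea–Paganini–Schmid [AMOPS25], which extends [DLS20]. There, the Wigner function is formed after transporting two sections to their geodesic midpoint. The connection then enters compositions only through holonomies, and hence only through its curvature. For electromagnetic fields, this Wigner function and its formal evolution equation go back to [Str56, SJV86], and a calculus for smooth fields was developed in [MP04]. We apply the construction to the unknown connection $\nabla-iA/\hbar$. Its curvature is of size $\hbar^{-1}$ and is controlled only in $L^2$, so asymptotic expansions are unavailable and we work with exact identities.

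The aim of this paper is to prove the limit for point charges, for all times and for all data of bounded mass and energy (Theorem 5.1). We also prove strong convergence to classical solutions (Theorem 5.2). Three observations replace the pointwise bounds of the classical theory:

- The Pauli principle gives uniform integrability above $L^2$ for the Fourier transform of the Wigner function.
- At the midpoint, the curvature correction to the momentum carries a weight that vanishes at the base point. This makes the correction $O(\hbar^{1/10})$ in a suitable norm.
- The magnetic force involves only averages of the field along segments, and these damp frequencies far above $\hbar^{-1}$.

We obtain no convergence rate, and we do not treat the Maxwell–Dirac system, whose energy is not bounded below.

### Structure of the paper

Section 2 introduces the quantum and classical systems and the energy bounds. Section 3 develops the covariant Wigner calculus for square-integrable curvature. In Section 4, we identify the limiting moments and prove velocity averaging. The two limit theorems are proved in Section 5 and illustrated in Section 6. Appendix A constructs global solutions of the quantum systems.

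## 2 Analytic preliminaries

In this section, we fix the notation and the notions of solution.

### 2.1 States and densities

Let $\hbar\in(0,1]$. Operators act on $L^2(\mathbb R^3;\mathbb C^2)$ and are identified with their kernels $Q(X,Y)$. We write $\operatorname{tr}$ for the matrix trace, $\sigma$ for the vector of Pauli matrices, and

$$\operatorname{Tr}_\hbar=(2\pi\hbar)^3\operatorname{Tr},\qquad \|Q\|_\hbar^2=\operatorname{Tr}_\hbar(Q^*Q).$$

The real potentials $A,V$ belong to $\dot H^1=\{u\in L^6:\nabla u\in L^2\}$, with $\operatorname{div}A=0$. We set

$$B=\operatorname{curl}A,\qquad \Pi=-i\hbar\nabla-A,\qquad \omega=(1+\Pi^2)^{1/2},$$

where $\Pi^2$ is defined by its quadratic form on $H^1$. The Hamiltonian is

$$H=\varepsilon(|\Pi|)-\tfrac{\kappa\hbar}{2}\,\sigma\cdot B+V, \tag{2.1}$$

and we treat two cases together:

- **(P)** $\varepsilon(r)=r^2/2$ and $\kappa\in[0,1]$. This includes the Schrödinger ($\kappa=0$) and Pauli ($\kappa=1$) operators.
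- **(R)** $\varepsilon(r)=(1+r^2)^{1/2}$ and $\kappa=0$.

**Definition 2.1 (State).** A *state* is a trace class operator $\gamma$ with $0\le\gamma\le1$ and $\operatorname{Tr}(\varepsilon(|\Pi|)\gamma)<\infty$.

For a trace class operator $Q\ge0$, write $(2\pi\hbar)^3Q(X,Y)=\Psi(X)\Psi(Y)^*$, where the columns of $\Psi$ are suitably weighted eigenfunctions. We define

$$\rho[Q]=|\Psi|^2,\quad \Sigma[Q]=\operatorname{tr}(\sigma\Psi\Psi^*),\quad j[Q]=\operatorname{Re}\operatorname{tr}\big((\Pi\Psi)\Psi^*\big),\quad T[Q]=\|\Pi\Psi\|_2^2 .$$

Left and right multiplication by $\Pi^2$ define commuting self-adjoint operators $\mathcal L_+,\mathcal L_-$ on the Hilbert–Schmidt class. To a state we associate

$$\Gamma=m(\mathcal L_+,\mathcal L_-)\gamma,\qquad m(a,b)=\begin{cases}1&\text{in case (P)},\\[2pt] 2\big/\big(\sqrt{1+a}+\sqrt{1+b}\big)&\text{in case (R)}.\end{cases}$$

Since $\frac12(a-b)m(a,b)=\varepsilon(\sqrt a)-\varepsilon(\sqrt b)$, we have

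$$[\varepsilon(|\Pi|),\gamma]=[\tfrac12\Pi^2,\Gamma]=\sum_j[\Pi_j,N_j],\qquad N=\tfrac12(\Pi\Gamma+\Gamma\Pi). \tag{2.2}$$

In case (R), $\Gamma=2\int_0^\infty e^{-s\omega}\gamma e^{-s\omega}\,ds$, and therefore

$$0\le\Gamma\le1,\qquad \operatorname{Tr}_\hbar\Gamma+T[\Gamma]=\operatorname{Tr}_\hbar(\omega\gamma). \tag{2.3}$$

### 2.2 The quantum and classical systems

With $E=-\partial_tA-\nabla V$, the quantum system is

$$i\hbar\,\partial_t\gamma=[H,\gamma], \tag{2.4}$$

$$\partial_tE=\operatorname{curl}B-J,\quad \partial_tB=-\operatorname{curl}E,\quad \operatorname{div}E=\rho,\quad \operatorname{div}B=0, \tag{2.5}$$

where $\rho=\rho[\gamma]$ and $J=j[\Gamma]+\frac{\kappa\hbar}2\operatorname{curl}\Sigma[\gamma]$. Its energy is

$$\mathcal E_\hbar=\operatorname{Tr}_\hbar(\varepsilon(|\Pi|)\gamma)-\frac{\kappa\hbar}2\int\Sigma[\gamma]\cdot B+\frac12\int\big(|E|^2+|B|^2\big).$$

The current $J$ is minus the variational derivative, with respect to $A$, of the first two terms.

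**Definition 2.2 (Finite-energy solution).** A *finite-energy solution* consists of states $\gamma(t)$ and potentials $A,V\in L^\infty(\mathbb R_+;\dot H^1)$, with $\operatorname{div}A=0$ and $\partial_tA\in L^\infty(\mathbb R_+;L^2)$, such that:

1. $\gamma$ is weakly continuous on $[0,\infty)$ in the Hilbert–Schmidt class, and $E,B$ are weakly continuous in $L^2$.
2. Equations (2.4) and (2.5) hold as distributions, with the kinetic commutator given by (2.2), and $\operatorname{div}E=\rho$ for every $t$.
3. $\operatorname{Tr}\gamma$, $\operatorname{Tr}\gamma^2$ and $\mathcal E_\hbar$ never exceed their initial values.

Such solutions exist for all finite-energy data, by Proposition A.1.

Let $\hat v=\nabla_v\,\varepsilon(|v|)$. The classical system consists of

$$\partial_tf+\hat v\cdot\nabla_xf+\nabla_v\cdot\big((E+\hat v\times B)f\big)=\tfrac{i\kappa}2[\sigma\cdot B,f] \tag{2.6}$$

for a Hermitian $2\times2$ matrix $f(t,x,v)$, together with (2.5) for $\rho=\int\operatorname{tr}f\,dv$ and $J=\int\hat v\operatorname{tr}f\,dv$. Thus $(\operatorname{tr}f,E,B)$ solves the usual Vlasov–Maxwell system. The classical energy is

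$$\mathcal E=\iint\varepsilon(|v|)\operatorname{tr}f\,dx\,dv+\frac12\int\big(|E|^2+|B|^2\big)\,dx.$$

### 2.3 Energy bounds

We use the diamagnetic and magnetic Lieb–Thirring inequalities [LS10, Ch. 4]:

$$|e^{-s\Pi^2}\psi|\le e^{s\hbar^2\Delta}|\psi|,\qquad \hbar\big|\nabla|\Psi|\big|\le|\Pi\Psi|,\qquad \int\rho[Q]^{5/3}\le c\,T[Q]\quad(0\le Q\le1). \tag{2.7}$$

Fix $M>0$, and call a configuration $(\gamma,A,E)$ *bounded* if $\operatorname{Tr}_\hbar\gamma+\mathcal E_\hbar\le M$. Implicit constants may depend on $M$ but not on $\hbar$. The notation $o(1)$ refers to $\hbar\to0$, uniformly over bounded configurations.

**Lemma 2.1.** *Every bounded configuration satisfies*

$$\|E\|_2+\|B\|_2+\operatorname{Tr}_\hbar(\omega\gamma)+\operatorname{Tr}_\hbar\Gamma+T[\Gamma]+\|\rho[\Gamma]\|_{5/3}\lesssim1,\qquad \kappa\hbar\Big|\int\Sigma[\gamma]\cdot B\Big|\lesssim\hbar^{1/4}.$$

*Proof.* Case (R) follows from (2.3) and (2.7).

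In case (P), the first two terms of $\mathcal E_\hbar$ add up to $\frac{1-\kappa}2\|\Pi\Psi\|_2^2+\frac\kappa2\|\sigma\cdot\Pi\Psi\|_2^2\ge0$. This bounds the fields. Put $T=T[\gamma]$. By (2.7) and the Sobolev inequality, $\|\rho\|_{5/3}\lesssim T^{3/5}$ and $\|\rho\|_3\lesssim\hbar^{-2}T$. Since $|\Sigma|\le\rho$,

$$\hbar\Big|\int\Sigma\cdot B\Big|\lesssim\hbar\,\|\rho\|_{5/3}^{5/8}\|\rho\|_3^{3/8}\lesssim\hbar^{1/4}T^{3/4}.$$

Hence $T\lesssim1+T^{3/4}$, and all the claims follow. ∎

## 3 Covariant Wigner calculus with square-integrable curvature

In this section, we define the Wigner function, derive its exact evolution equation, and estimate the terms that appear in it.

### 3.1 Definition of the Wigner function

For a field $F$ on $\mathbb R^3$, set

$$\bar F(x,y)=\int_{-1/2}^{1/2}F(x+s\hbar y)\,ds,\quad \tilde F(x,y)=\int_{-1/2}^{1/2}s\,F(x+s\hbar y)\,ds,\quad F^\pm(x,y)=F\big(x\pm\tfrac{\hbar y}2\big).$$

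For each $y$, these functions have $L^2_x$ norm at most $\|F\|_2$.

**Definition 3.1 (Covariant Wigner function).** Let $\theta=y\cdot\bar A$. For a Hilbert–Schmidt operator $Q$, set

$$\mathcal G[Q](x,y)=(2\pi\hbar)^3e^{-i\theta(x,y)}\,Q\big(x+\tfrac{\hbar y}2,\,x-\tfrac{\hbar y}2\big).$$

The *Wigner function* of a state $\gamma$ is $f_\hbar(x,v)=(2\pi)^{-3}\int e^{-iv\cdot y}\,\mathcal G[\gamma](x,y)\,dy$.

For every potential $A$, we have

$$\|\mathcal G[Q]\|_2^2=(2\pi)^3\|Q\|_\hbar^2,\qquad \|f_\hbar\|_2=\|\gamma\|_\hbar. \tag{3.1}$$

**Remark 3.1.** Parallel transport from $x+\hbar y$ to $x$ defines the unitary operator

$$(\mathcal T_y\Psi)(x)=e^{-i\int_0^1y\cdot A(x+s\hbar y)\,ds}\,\Psi(x+\hbar y).$$

On $H^1$ it satisfies $\frac{d}{ds}\mathcal T_{sy}=i\,\mathcal T_{sy}\,y\cdot\Pi$. For $Q\ge0$ and $\Psi$ as in Section 2.1,

$$\mathcal G[Q](x,y)=(\mathcal T_{y/2}\Psi)(x)\,(\mathcal T_{-y/2}\Psi)(x)^*. \tag{3.2}$$

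Thus $f_\hbar$ is the Wigner function of [AMOPS25, Def. 3.1] for the connection $\nabla-iA/\hbar$, summed over the orbitals. On flat space, no cut-off or Van Vleck–Morette factor is needed.

We use the notation

$$G=\mathcal G[\gamma],\qquad U=\mathcal G[\Gamma],\qquad K=\mathcal G[N],$$

and add a subscript $\hbar$ when taking limits.

### 3.2 Moyal equation

The function $\theta$ is real and lies in $H^1_{\rm loc}$. Hence the product of $e^{-i\theta}$ and a test function is a bounded, compactly supported $H^1$ function. By mollification, such functions can be paired with any sum of an $L^1_{\rm loc}$ function and first derivatives of $L^2$ functions, and the Leibniz rule holds. This gives meaning to the following computations.

**Lemma 3.1.** *For every Hilbert–Schmidt operator $Q$,*

$$\mathcal G\big[\hbar^{-1}[\Pi,Q]\big]=(-i\nabla_x+y\times\bar B)\,\mathcal G[Q],\qquad \mathcal G\big[\tfrac12(\Pi Q+Q\Pi)\big]=(-i\nabla_y+\hbar\,y\times\tilde B)\,\mathcal G[Q].$$

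*Proof.* In the variables $(x,y)$, the two operations act on kernels as $-i\nabla_x-\hbar^{-1}(A^+-A^-)$ and $-i\nabla_y-\frac12(A^++A^-)$. Apply the fundamental theorem of calculus to $A(x+s\hbar y)$ and to $sA(x+s\hbar y)$. This gives

$$\nabla_x\theta-\hbar^{-1}(A^+-A^-)=y\times\bar B,\qquad \nabla_y\theta-\tfrac12(A^++A^-)=\hbar\,y\times\tilde B .$$

Conjugation by $e^{i\theta}$ proves the claim. ∎

The terms containing $B$ are the infinitesimal holonomies created by moving the endpoints of the segment. They correspond to the holonomy factors in the star product of [AMOPS25, Thm. 3.1].

**Proposition 3.1 (Moyal equation).** *Every finite-energy solution satisfies*

$$\partial_tG+\nabla_x\cdot K=S,\qquad K=-i\nabla_yU+\mathcal R,\qquad \mathcal R=\hbar\,(y\times\tilde B)\,U, \tag{3.3}$$

*where*

$$S=i\,y\cdot\bar E\,G-i\,(y\times\bar B)\cdot K+\tfrac{i\kappa}2\big(\sigma\cdot B^+\,G-G\,\sigma\cdot B^-\big). \tag{3.4}$$

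*Proof.* We have $\partial_t\theta+\hbar^{-1}(V^+-V^-)=-y\cdot\bar E$. Hence $\mathcal G$ maps $i\hbar\partial_t\gamma-[V,\gamma]$ to $\hbar(i\partial_t+y\cdot\bar E)G$. By (2.2) and Lemma 3.1, it maps the kinetic commutator to $\hbar(-i\nabla_x+y\times\bar B)\cdot K$. The spin term is a multiplication operator. Dividing by $i\hbar$ gives the first equation. The second is Lemma 3.1 applied to $\Gamma$. ∎

### 3.3 Uniform estimates

For $R>0$, let $P_R=e^{-\Pi^2/R^2}$. The splitting in the next proof is in the spirit of Rumin's proof of the Lieb–Thirring inequality [Rum11].

**Proposition 3.2.** *Every bounded configuration satisfies:*

1. $\|G\|_2+\|U\|_2+\|K\|_2\lesssim1$.
2. $\|\mathcal G[P_R\gamma P_R]\|_\infty\lesssim R^3$ *and* $\|G-\mathcal G[P_R\gamma P_R]\|_2\lesssim R^{-1/2}$.
3. $\|G\|_{9/4}+\|U\|_{9/4}\lesssim1$.
4. *For every $L>0$,* $\ \big\|\int_{|y|\le L}|\mathcal R|\,dy\big\|_{L^2_x}\le c_L\,\hbar^{1/10}$.

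*Proof.* (1) Use (3.1), the bounds $0\le\gamma,\Gamma\le1$, and $\|\Pi\Gamma\|_\hbar^2\le T[\Gamma]$.

(2) The diamagnetic inequality gives $\|P_R\|_{L^2\to L^\infty}^2\lesssim(R/\hbar)^3$. Since $\|\gamma\|\le1$, the same quantity bounds the kernel of $P_R\gamma P_R$. Moreover, $1-e^{-r^2/R^2}\le(r/R)^{1/2}$, so

$$\|\gamma-P_R\gamma P_R\|_\hbar\le2\|(1-P_R)\gamma^{1/2}\|_\hbar\le2R^{-1/2}\big(\operatorname{Tr}_\hbar\omega\gamma\big)^{1/2}.$$

(3) By (2) and Chebyshev's inequality, the set $\{|G|>cR^3\}$ has measure $O(R^{-7})$ for a suitable $c$. So $G$ is bounded in weak $L^{7/3}$ and in $L^2$, hence in $L^{9/4}$. The same argument applies to $\Gamma$.

(4) Minkowski's inequality and the substitution $x'=x+s\hbar y$ give

$$\|\tilde B(x,\cdot)\|_{L^2(|y|\le L)}\le\int_{-1/2}^{1/2}\frac{|s|\,ds}{(|s|\hbar)^{3/2}}\ \|B\|_{L^2(|x'-x|\le L\hbar/2)}\lesssim\hbar^{-3/2}\|B\|_{L^2(|x'-x|\le L\hbar/2)} .$$

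The weight $s$ is what makes this integral converge. Next, let $\Omega$ be any ball of radius $L\hbar$. Since $\Gamma^2\le\Gamma$, Lemma 2.1 gives

$$\iint_{x+\hbar y/2\in\Omega}|U|^2\,dx\,dy\le(2\pi)^3\int_\Omega\rho[\Gamma]\lesssim|\Omega|^{2/5}\le c_L\hbar^{6/5}.$$

By the Cauchy–Schwarz inequality in $y$ and Fubini's theorem,

$$\int\Big(\int_{|y|\le L}|\mathcal R|\,dy\Big)^2dx\le\frac{c_L}{\hbar}\int|B(x')|^2\iint_{|x+\hbar y/2-x'|\le L\hbar}|U|^2\,dx\,dy\,dx'\le c_L\hbar^{1/5}.\qquad∎$$

### 3.4 Functions of the kinetic momentum

Let $D_y=-i\nabla_y$ and $D_\pm=D_y\mp\frac{i\hbar}2\nabla_x$. Lemma 3.1 can be rewritten as

$$\mathcal G[\Pi Q]=(D_++\hbar b_+)\mathcal G[Q],\quad \mathcal G[Q\Pi]=(D_-+\hbar b_-)\mathcal G[Q],\quad b_\pm=y\times\big(\tilde B\pm\tfrac12\bar B\big). \tag{3.5}$$

**Lemma 3.2.** *Let $g\in C_0([0,\infty)^2)$. Then*

$$\mathcal G[g(\mathcal L_+,\mathcal L_-)Q]-g(D_+^2,D_-^2)\,\mathcal G[Q]\to0\quad\text{in }L^1_{\rm loc}$$

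*as $\hbar\to0$, uniformly for $\|Q\|_\hbar+\|B\|_2\lesssim1$.*

*Proof.* Let $\mathcal W=L^1((1+|y|)^{-3}dx\,dy)$. Since $\|b_\pm(\cdot,y)\|_2\le|y|\,\|B\|_2$, multiplication by $b_\pm$ is uniformly bounded from $L^2$ to $\mathcal W$.

For $\lambda>0$, the operators $(\lambda+D_\pm^2)^{-1}$ and $D_\pm(\lambda+D_\pm^2)^{-1}$ have the form

$$u\mapsto\int k(z)\,u\big(x+\tfrac{\hbar z}2,\,y\pm z\big)\,dz .$$

Up to constant factors, $k$ is the Yukawa kernel or its gradient. These kernels are integrable and decay exponentially, so the operators are uniformly bounded on $\mathcal W$.

Put $\Xi=(\lambda+\Pi^2)^{-1}Q$, so that $\|\Xi\|_\hbar+\|\Pi\Xi\|_\hbar\le c_\lambda$. Applying (3.5) twice gives

$$\mathcal G[Q]=(\lambda+D_+^2)\,\mathcal G[\Xi]+\hbar D_+\cdot\big(b_+\mathcal G[\Xi]\big)+\hbar\,b_+\cdot\mathcal G[\Pi\Xi].$$

Hence $\mathcal G[\Xi]=(\lambda+D_+^2)^{-1}\mathcal G[Q]+O(\hbar)$ in $\mathcal W$. The same holds for right multiplication, with $D_-$.

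Composing the two statements proves the lemma for $g=(\lambda+a)^{-1}(\lambda'+b)^{-1}$. The closed span of these functions contains their derivatives in $\lambda,\lambda'$, so it equals $C_0([0,\infty)^2)$ by the Stone–Weierstrass theorem. Finally, by (3.1), a uniformly small change of $g$ produces an error that is small in $L^2$. ∎

We define

$$\mathsf M=m(D_+^2,D_-^2),\qquad \mathsf S_R=e^{-(D_+^2+D_-^2)/R^2}=\exp\big(R^{-2}(2\Delta_y+\tfrac{\hbar^2}2\Delta_x)\big).$$

Both operators have the form $u\mapsto\int u(x+\hbar z,y+z')\,d\mu(z,z')$, with a probability measure $\mu$ independent of $\hbar$. For $\mathsf M$ in case (R), this follows from

$$m(a,b)=2\int_0^\infty e^{-s\sqrt{1+a}}\,e^{-s\sqrt{1+b}}\,ds$$

and subordination to the heat semigroup. In particular, both are contractions on every $L^q$. Their commutators with a test function of $(t,x)$ tend to zero in operator norm on $L^2$.

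**Proposition 3.3.** *For bounded configurations, each $R>0$ and each compact set $\mathcal K\subset\mathbb R^6$,*

$$\|U-\mathsf MG\|_{L^2(\mathcal K)}=o(1),\qquad \|G-\mathsf S_RG\|_{L^2(\mathcal K)}\lesssim R^{-1/2}+o(1).$$

*Proof.* In case (P), $U=G=\mathsf MG$. In case (R), Lemma 3.2 shows that $U-\mathsf MG\to0$ in $L^1_{\rm loc}$. In both cases, it shows the same for $\mathcal G[P_R\gamma P_R]-\mathsf S_RG$. For fixed $R$, both differences are bounded in $L^{9/4}$ by Proposition 3.2, so they tend to zero in $L^2_{\rm loc}$. Now use Proposition 3.2(2). ∎

On Fourier modes $e^{ik\cdot x}$, the operator $\mathsf M$ acts as $m_{\hbar k}(D_y)$, where

$$m_\zeta(v)=m\big(|v+\tfrac\zeta2|^2,\,|v-\tfrac\zeta2|^2\big).$$

This function is positive, real analytic and even in $v$, and $m_0(v)\,v=\hat v$.

## 4 Compactness properties of the Wigner function

In this section, $\hbar\to0$ along a sequence. We first identify limits at a fixed time and then use the Moyal equation to obtain strong convergence.

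### 4.1 Limits of the moments

**Proposition 4.1.** *Consider bounded configurations such that $f_\hbar\rightharpoonup f$ in $L^2(\mathbb R^6)$. Then $0\le f\le1$, and*

$$\rho_\hbar\to\int\operatorname{tr}f\,dv,\qquad J_\hbar\to\int\hat v\operatorname{tr}f\,dv$$

*as distributions. Moreover,*

$$\iint\operatorname{tr}f\le\liminf\operatorname{Tr}_\hbar\gamma_\hbar,\qquad \iint\varepsilon(|v|)\operatorname{tr}f\le\liminf\operatorname{Tr}_\hbar\big(\varepsilon(|\Pi|)\gamma_\hbar\big).$$

*Proof.* By Propositions 3.2 and 3.3, the weak $L^2$ limits of $G_\hbar$, $U_\hbar$ and $K_\hbar$ are

$$G=\int e^{iv\cdot y}f\,dv,\qquad U=\int e^{iv\cdot y}m_0f\,dv,\qquad K=\int e^{iv\cdot y}\hat vf\,dv. \tag{4.1}$$

*Positivity.* Since $\|\nabla A_\hbar\|_2=\|B_\hbar\|_2$, a subsequence of $A_\hbar$ converges to some $A$ in $L^2_{\rm loc}$. Then $\theta_\hbar\to y\cdot A(x)$ in $L^2_{\rm loc}$, so $e^{i\theta_\hbar}G_\hbar\rightharpoonup e^{iy\cdot A}G$. This says that the ordinary Wigner function of $\gamma_\hbar$ converges weakly to $f(x,p-A(x))$.

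The Husimi function, its convolution with a Gaussian of width $\sqrt\hbar$, has the same limit. It is the expectation of $\gamma_\hbar$ in normalized coherent states, so it lies between $0$ and $1$. Hence $0\le f\le1$.

*Densities.* Let $Q$ be $\gamma_\hbar$ or $\Gamma_\hbar$, with associated $\Psi$. By Remark 3.1,

$$\|\mathcal T_y\Psi-\Psi\|_2\le|y|\,\|\Pi P_R\Psi\|_2+2\|(1-P_R)\Psi\|_2\lesssim|y|R^{1/2}+R^{-1/2}.$$

The choice $R=1/|y|$ gives $\|\mathcal T_y\Psi-\Psi\|_2\lesssim|y|^{1/2}$. We also have

$$\begin{aligned}\mathcal G[Q](x+\tfrac{\hbar y}2,y)&=(\mathcal T_y\Psi)\Psi^*,\\ \mathcal G[Q\Pi](x+\tfrac{\hbar y}2,y)&=(\mathcal T_y\Psi)(\Pi\Psi)^*,\\ \mathcal G[\Pi Q](x-\tfrac{\hbar y}2,y)&=(\Pi\Psi)(\mathcal T_{-y}\Psi)^*,\end{aligned}$$

where the last two identities are used only for $Q=\Gamma_\hbar$. Thus, for $\phi\in C_c^\infty(\mathbb R^3)$, the integrals in $x$ of $\phi$ against

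$$\operatorname{tr}G_\hbar(\cdot,y)-\rho_\hbar,\qquad \operatorname{tr}U_\hbar(\cdot,y)-\rho[\Gamma_\hbar],\qquad \operatorname{tr}K_\hbar(\cdot,y)-j[\Gamma_\hbar]$$

are all bounded by $c_\phi(|y|^{1/2}+|y|)$.

Average in $y$ against the centered Gaussian density $\eta_\delta$ with covariance $\delta^2I$, where $\delta\le1$. The first bound yields

$$\limsup_{\hbar\to0}\Big|\int\phi\rho_\hbar-\iint\phi\,e^{-\delta^2|v|^2/2}\operatorname{tr}f\Big|\le c_\phi\delta^{1/2}. \tag{4.2}$$

Monotone convergence as $\delta\to0$, first for $\phi\ge0$, gives the limit of $\rho_\hbar$ and the mass bound. In the same way, $\rho[\Gamma_\hbar]\to\int m_0\operatorname{tr}f\,dv$.

*Energy and current.* For $Q=\Gamma_\hbar$, (3.2) gives

$$|\mathcal T_{y/2}\Psi-\mathcal T_{-y/2}\Psi|^2=\rho[\Gamma_\hbar]^++\rho[\Gamma_\hbar]^--2\operatorname{Re}\operatorname{tr}U_\hbar .$$

The $x$-integral of the left side is at most $\|y\cdot\Pi\Psi\|_2^2$. Integrate against $\phi(x)\eta_\delta(y)$ with $0\le\phi\le1$ and pass to the limit:

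$$2\iint\phi\,\big(1-e^{-\delta^2|v|^2/2}\big)\,m_0\operatorname{tr}f\le\delta^2\liminf T[\Gamma_\hbar].$$

Fatou's lemma gives $\iint|v|^2m_0\operatorname{tr}f\le\liminf T[\Gamma_\hbar]$. This is the energy bound in case (P). In case (R), add $\iint m_0\operatorname{tr}f\le\liminf\operatorname{Tr}_\hbar\Gamma_\hbar$ and use (2.3).

In particular, $\hat v\operatorname{tr}f$ is integrable. The analogue of (4.2) for $K_\hbar$ and dominated convergence now give the limit of $j[\Gamma_\hbar]$. The spin current tends to zero because $\Sigma[\gamma_\hbar]$ is bounded in $L^1$. ∎

### 4.2 Velocity averaging

For $e\in L^2(\mathbb R^3_y)$, write $\langle u\rangle_e=\int ue\,dy$. Let $\mathcal F$ be the unitary Fourier transform in $(t,x)$, with dual variable $\xi=(\tau,k)$.

**Lemma 4.1.** *Let $u_\hbar$ be bounded in $L^2(\mathbb R^4\times\mathbb R^3)$, and let $u$ belong to this space. Suppose that $\langle u_\hbar\rangle_e\to\langle u\rangle_e$ in $L^2(\mathbb R^4)$ for all $e\in L^2$. Let $\zeta\mapsto e_\zeta$ be a continuous map from $\mathbb R^3$ to $L^2$ with relatively compact range. Then*

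$$\int\mathcal Fu_\hbar(\xi,y)\,e_{\hbar k}(y)\,dy\to\mathcal F\langle u\rangle_{e_0}\quad\text{in }L^2(d\xi).$$

*Proof.* If $e^1,\dots,e^n$ is a $\delta$-net for the range, then

$$\Big|\int\mathcal F(u_\hbar-u)\,e_{\hbar k}\,dy\Big|\le\delta\,\|\mathcal F(u_\hbar-u)\|_{L^2_y}+\sum_i\big|\mathcal F\langle u_\hbar-u\rangle_{e^i}\big| .$$

So the left side tends to zero in $L^2$. The remaining term $\int\mathcal Fu\,(e_{\hbar k}-e_0)\,dy$ tends to zero by dominated convergence. ∎

Step 1 of the next proof uses Murat's interpolation argument [Mur81]. Step 2 adapts the approach to averaging of [Gér91, PS98] to a symbol that depends on $\hbar k$.

**Proposition 4.2 (Velocity averaging).** *Consider finite-energy solutions with bounded initial configurations, such that $f_\hbar(t)\rightharpoonup f(t)$ in $L^2$ for every $t$. Define $G$ and $K$ by (4.1). Then $G_\hbar\to G$ in $L^2_{\rm loc}((0,\infty)\times\mathbb R^6)$. Moreover, for every $e\in L^2$,*

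$$\langle G_\hbar\rangle_e\to\langle G\rangle_e,\qquad \langle K_\hbar\rangle_e\to\langle K\rangle_e\qquad\text{in }L^2_{\rm loc}((0,\infty)\times\mathbb R^3).$$

*Proof.* Fix $\phi\in C_c^\infty((0,\infty)\times\mathbb R^3)$ and put $u_\hbar=\phi G_\hbar$. By the uniform $L^2$ bounds, it suffices to treat $e\in C_c^\infty$.

*Step 1: compactness of the source.* By (3.3),

$$\begin{aligned}w^e_\hbar&:=\partial_t\langle u_\hbar\rangle_e+i\nabla_x\cdot\big(\phi\langle U_\hbar\rangle_{\nabla e}\big)\\&\phantom{:}=\Big(\phi\langle S_\hbar\rangle_e+\partial_t\phi\,\langle G_\hbar\rangle_e+\nabla\phi\cdot\langle K_\hbar\rangle_e\Big)-\nabla_x\cdot\big(\phi\langle\mathcal R_\hbar\rangle_e\big).\end{aligned}$$

By (3.4) and Proposition 3.2(1), the first bracket is bounded in $L^1(\mathbb R^4)$ and has fixed compact support. By Proposition 3.2(4), $\phi\langle\mathcal R_\hbar\rangle_e\to0$ in $L^2$, and hence in $L^{5/4}$.

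The kernel of $\Lambda=(1-\Delta_{t,x})^{-1/2}$ lies in $L^{5/4}(\mathbb R^4)$. The Riesz–Kolmogorov criterion therefore shows that $\Lambda w_\hbar^e$ is precompact in $L^{5/4}$. It is bounded in $L^{9/4}$, by the first line above and Proposition 3.2(3). So $w_\hbar^e$ is precompact in $H^{-1}$.

By Proposition 3.3, for every $e'\in C_c^\infty$,

$$\phi\langle U_\hbar\rangle_{e'}-\langle\mathsf Mu_\hbar\rangle_{e'}\to0\quad\text{in }L^2. \tag{4.3}$$

Hence $z_\hbar^e=\partial_t\langle u_\hbar\rangle_e+i\nabla_x\cdot\langle\mathsf Mu_\hbar\rangle_{\nabla e}$ is also precompact in $H^{-1}$.

*Step 2: frequencies $\hbar|k|\le Z$.* Write $\nu=\xi/|\xi|=(\nu_0,\nu')$. Since $m_\zeta$ is even,

$$\mathcal Fz_\hbar^e=i|\xi|\int\mathcal Fu_\hbar\ \ell_{\nu,\hbar k}(D_y)e\ dy,\qquad \ell_{\nu,\zeta}(v)=\nu_0-m_\zeta(v)\,\nu'\cdot v .$$

The function $\ell_{\nu,\zeta}$ is real analytic and not identically zero, so its zero set has measure zero. Therefore $\ell_{\nu,\zeta}(D_y)C_c^\infty$ is dense in $L^2$.

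Fix $e$ and $\delta,Z>0$. By continuity in $(\nu,\zeta)$ and compactness, there are $e^1,\dots,e^n\in C_c^\infty$ with

$$\min_i\|e-\ell_{\nu,\zeta}(D_y)e^i\|_2\le\delta\qquad\text{for all }\nu\in S^3,\ |\zeta|\le Z .$$

On $\{\hbar|k|\le Z\}$ we obtain

$$|\mathcal F\langle u_\hbar\rangle_e|\le\delta\,\|\mathcal Fu_\hbar\|_{L^2_y}+|\xi|^{-1}\sum_i|\mathcal Fz_\hbar^{e^i}|. \tag{4.4}$$

By Step 1, the $L^2$ norm of the last term over $\{|\xi|>\varrho\}$ tends to zero as $\varrho\to\infty$, uniformly in $\hbar$.

*Step 3: frequencies $\hbar|k|>Z$.* By Proposition 3.3, for each $L$,

$$\|u_\hbar-\mathsf S_Ru_\hbar\|_{L^2(|y|\le L)}\lesssim R^{-1/2}+o(1). \tag{4.5}$$

The symbol of $\mathsf S_R$ is at most $e^{-Z^2/(2R^2)}$ on $\{\hbar|k|>Z\}$. Taking $R=Z^{1/2}$, we find that $\mathcal F\langle u_\hbar\rangle_e$ has $L^2$ norm $O(Z^{-1/4})+o(1)$ on this set. Since $Z$ and $\delta$ are arbitrary, this bound and (4.4) give

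$$\lim_{\varrho\to\infty}\ \limsup_{\hbar\to0}\int_{|\xi|>\varrho}|\mathcal F\langle u_\hbar\rangle_e|^2\,d\xi=0 .$$

The functions $\langle u_\hbar\rangle_e$ have a fixed compact support and converge weakly. Hence they converge strongly to $\phi\langle G\rangle_e$.

*Step 4: the remaining claims.* For each $y$, the function $(e^{2\Delta_y/R^2}u_\hbar)(\cdot,y)$ is an average $\langle u_\hbar\rangle_e$ with Gaussian $e$, so it converges in $L^2(\mathbb R^4)$. Also $e^{\hbar^2\Delta_x/(2R^2)}\to1$ strongly. By dominated convergence in $y$, $\mathsf S_Ru_\hbar$ converges in $L^2(|y|\le L)$. By (4.5), so does $u_\hbar$.

Finally, the family $e_\zeta=m_\zeta(D_y)\nabla e$ is constant in case (P). In case (R), it is continuous and tends to zero at infinity, since $m_\zeta\le2/|\zeta|$. Lemma 4.1 and (4.3) give

$$\phi\langle K_\hbar\rangle_e=i\phi\langle U_\hbar\rangle_{\nabla e}+\phi\langle\mathcal R_\hbar\rangle_e\to i\phi\langle G\rangle_{m_0(D_y)\nabla e}=\phi\langle K\rangle_e\quad\text{in }L^2.\qquad∎$$

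## 5 The semiclassical limit

We now pass to the limit in the Moyal equation, and then show that the limit is unique whenever a classical solution exists.

### 5.1 Convergence to global weak solutions

**Theorem 5.1.** *In either case (P) or (R), let $\hbar\to0$ along a sequence, and let $(\gamma_\hbar,A_\hbar,V_\hbar)$ be finite-energy solutions with*

$$\sup_\hbar\big(\operatorname{Tr}_\hbar\gamma_\hbar(0)+\mathcal E_\hbar(0)\big)<\infty .$$

*Then there are a subsequence and a triple $(f,E,B)$, weakly continuous in $L^2$ on $[0,\infty)$, with the following properties.*

1. *$(f_\hbar,E_\hbar,B_\hbar)(t)\rightharpoonup(f,E,B)(t)$ in $L^2$, locally uniformly in $t\ge0$. The charge and current densities converge as distributions for every $t$.*
2. *For every $\varphi\in L^2(\mathbb R^3)$, the averages $\int f_\hbar\varphi(v)\,dv$ converge strongly in $L^2_{\rm loc}(dt\,dx)$.*
3. *$(f,E,B)$ is a global distributional solution of the Vlasov–Maxwell system (2.5)–(2.6).*
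4. *For every $t$, we have $0\le f(t)\le1$, $\iint\operatorname{tr}f(t)=\iint\operatorname{tr}f(0)<\infty$, and*
$$\|f(t)\|_2\le\liminf\|f_\hbar(0)\|_2,\qquad \mathcal E(t)\le\liminf\mathcal E_\hbar(0).$$

*Proof.* The configurations are bounded at all times. By (3.3), (2.5) and Proposition 3.2, the pairings of $G_\hbar$, $E_\hbar$ and $B_\hbar$ with a fixed test function are uniformly Lipschitz in $t$. The Arzelà–Ascoli theorem gives the weak convergence in (1).

Proposition 4.1 gives the convergence of the densities. Together with (3.1) and Lemma 2.1, it also gives the inequalities in (4). Maxwell's equations pass to the limit by linearity. They imply $\partial_t\rho+\operatorname{div}J=0$ with $\rho,J\in L^\infty_tL^1_x$, so the mass is conserved. Claim (2) is contained in Proposition 4.2.

It remains to find the limit of (3.4). The fields $\bar E_\hbar$ and $B_\hbar^\pm$ converge weakly in $L^2_{\rm loc}(dt\,dx\,dy)$ to $E$ and $B$, while $G_\hbar$ converges strongly. So the electric and spin terms converge.

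For the magnetic term, test with $\phi(t,x)e(y)$ and extend $B_\hbar$ by zero outside a bounded time interval. By Plancherel's theorem, each component of the result has the form

$$\int\mathcal FB_\hbar(-\xi)\left(\int\mathcal F(\phi K_\hbar)(\xi,y)\,e_{\hbar k}(y)\,dy\right)d\xi,\qquad e_\zeta(y)=\frac{\sin(\zeta\cdot y/2)}{\zeta\cdot y/2}\,y_j\,e(y).$$

The map $\zeta\mapsto e_\zeta$ is continuous into $L^2$, and $\|e_\zeta\|_2^2\lesssim|\zeta|^{-1}$. Its range is therefore relatively compact. By Proposition 4.2 and Lemma 4.1, the inner integral converges strongly in $L^2(d\xi)$. Since $B_\hbar$ converges weakly, the product converges. We conclude that

$$\partial_tG+\nabla_x\cdot K=i\,y\cdot E\,G-i\,(y\times B)\cdot K+\tfrac{i\kappa}2[\sigma\cdot B,G].$$

The $L^2$ bounds allow Schwartz test functions in $y$. By (4.1), the Fourier transform of this equation is (2.6). ∎

### 5.2 Strong convergence to classical solutions

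A *classical solution* on $[0,t_*]$ is a $C^1$ solution $(f_*,E_*,B_*)$ of (2.5)–(2.6) such that $f_*$ has compact support and the fields are bounded and continuous in time with values in $L^2$. It conserves $\|f_*\|_2$ and its energy $\mathcal E_*$. We abbreviate $F=(E,B)$.

**Theorem 5.2.** *In the setting of Theorem 5.1, let $(f_*,F_*)$ be a classical solution on $[0,t_*]$. Suppose that*

$$f_\hbar(0)\to f_*(0)\ \text{ and }\ F_\hbar(0)\to F_*(0)\ \text{ in }L^2,\qquad \limsup\mathcal E_\hbar(0)\le\mathcal E_* .$$

*Then, without passing to a subsequence,*

$$\sup_{0\le t\le t_*}\Big(\|f_\hbar(t)-f_*(t)\|_2+\|F_\hbar(t)-F_*(t)\|_2\Big)\to0 .$$

*Proof.* Let $(f,F)$ be any limit given by Theorem 5.1. We show that it equals $(f_*,F_*)$ by a relative energy argument in the style of [Daf79].

*A weight in velocity.* Choose $r_0\ge1$ such that $|v|\le r_0$ on the support of $f_*$, and put $r(t)=r_0+3\|E_*\|_\infty t$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define

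$$w(t,v)=\int_0^{|v|}\varepsilon'(s)\,\chi(s-r(t))\,ds,\qquad \beta(t,v)=\varepsilon(|v|)-w(t,v).$$

Then $w\ge0$, $w$ vanishes on the support of $f_*$, and $\nabla_v\beta$ has compact support in $v$.

The function $\varepsilon'$ is increasing, and $\varepsilon'(s+2)\le3\varepsilon'(s)$ for $s\ge1$. Hence $\partial_tw\le-\dot r\,\varepsilon'(r)\chi(|v|-r)$, and this gives $\partial_tw+E_*\cdot\nabla_vw\le0$ for $|v|\le r+2$. For $|v|\ge r+2$, we have $|\nabla_vw|\le3\varepsilon'(|v|-1)\le3w$. Thus, everywhere,

$$\partial_tw+E_*\cdot\nabla_vw\le3\|E_*\|_\infty\,w. \tag{5.1}$$

*The relative energy.* Set

$$\mathcal H_1=\tfrac12\|F-F_*\|_2^2+\iint w\operatorname{tr}f=\mathcal E-\iint\beta\operatorname{tr}f-\int F\cdot F_*+\tfrac12\|F_*\|_2^2 .$$

Test the trace of (2.6) with $\beta$. The magnetic term vanishes because $\beta$ is radial, and the part of $\beta$ that is constant in $v$ is handled by conservation of mass. Test (2.5) with $F_*$. Spatial cut-offs are removed using the finite mass and energy. We obtain

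$$\frac d{dt}\iint\beta\operatorname{tr}f=\iint(\partial_t\beta+E\cdot\nabla_v\beta)\operatorname{tr}f,\qquad \frac d{dt}\int F\cdot F_*=-\int(J\cdot E_*+J_*\cdot E).$$

We also have $\frac d{dt}\frac12\|F_*\|_2^2=-\int J_*\cdot E_*$, $\ \mathcal E(t)\le\mathcal E(0)$ and $\hat v=\nabla_v\beta+\nabla_vw$. Therefore

$$\mathcal H_1(t)\le\int_0^t\!\iint\Big((\partial_tw+E_*\cdot\nabla_vw)\operatorname{tr}f-(E-E_*)\cdot\nabla_v\beta\,\operatorname{tr}(f-f_*)\Big). \tag{5.2}$$

Next, let $\mathcal H_2=\frac12\|f-f_*\|_2^2$, so that $\mathcal H_2\le\|f_*(0)\|_2^2-\iint\operatorname{tr}(ff_*)$. Testing (2.6) with $f_*$ gives $\frac d{dt}\iint\operatorname{tr}(ff_*)=\iint\operatorname{tr}(f\Theta)$, where

$$\Theta=\big(E-E_*+\hat v\times(B-B_*)\big)\cdot\nabla_vf_*-\tfrac{i\kappa}2[\sigma\cdot(B-B_*),f_*].$$

Here $\iint\operatorname{tr}(f_*\Theta)=0$ and $\|\Theta\|_2\lesssim\|F-F_*\|_2$. Combining this with (5.1) and (5.2), we get

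$$(\mathcal H_1+\mathcal H_2)(t)\le c\int_0^t(\mathcal H_1+\mathcal H_2).$$

Grönwall's lemma gives $(f,F)=(f_*,F_*)$. So the whole sequence converges weakly.

*Strong convergence.* Let $t_\hbar\to t$ in $[0,t_*]$. Then $f_\hbar(t_\hbar)\rightharpoonup f_*(t)$ and $\limsup\|f_\hbar(t_\hbar)\|_2\le\|f_*(t)\|_2$, so this convergence is strong. By Proposition 4.1, Lemma 2.1 and the energy inequality,

$$\limsup\tfrac12\|F_\hbar(t_\hbar)\|_2^2\le\mathcal E_*-\iint\varepsilon(|v|)\operatorname{tr}f_*(t)=\tfrac12\|F_*(t)\|_2^2 .$$

So the fields converge strongly as well. Since $(f_*,F_*)$ is continuous in $L^2$, the convergence is uniform in time. ∎

## 6 Examples

In this section, we construct data for Theorem 5.2 and describe the limits in the two physical cases.

**Example 6.1 (Covariant coherent states).** Let $(f_*,F_*)$ be a classical solution with $0\le f_*\le1$, and let $A$ be the Coulomb potential of $B_*(0)$. Take a real $\chi\in C_c^\infty$ with $\|\chi\|_2=1$, and set

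$$\varphi_{q,v}(X)=\hbar^{-3/4}\chi\Big(\frac{X-q}{\sqrt\hbar}\Big)\exp\Big(\frac i\hbar(X-q)\cdot\Big(v+\int_0^1A(q+s(X-q))\,ds\Big)\Big),$$

$$\gamma_\hbar(0)=(2\pi\hbar)^{-3}\iint|\varphi_{q,v}\rangle\langle\varphi_{q,v}|\otimes f_*(0,q,v)\,dq\,dv .$$

The $\varphi_{q,v}$ resolve the identity. Hence $0\le\gamma_\hbar(0)\le1$ and $\|f_\hbar(0)\|_2\le\|f_*(0)\|_2$.

The phase in $G_\hbar(0)$ differs from $v\cdot y$ by $\hbar^{-1}$ times the magnetic flux through a triangle of area $O(\hbar^{3/2}|y|)$. So $G_\hbar(0)$ converges pointwise and boundedly to $\int e^{iv\cdot y}f_*(0)\,dv$. With the norm bound, this gives $f_\hbar(0)\to f_*(0)$ in $L^2$.

Finally, $\|(\Pi-v)\varphi_{q,v}\|_2=O(\hbar^{1/2})$ and $\rho_\hbar(0)\to\rho_*(0)$ in $L^{6/5}$. The choice

$$E_\hbar(0)=E_*(0)-\nabla(-\Delta)^{-1}\big(\rho_\hbar(0)-\rho_*(0)\big)$$

therefore satisfies Gauss's law and all hypotheses of Theorem 5.2.

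**Example 6.2 (Maxwell–Pauli).** In case (P), write $f=\frac12(f_0+\mathbf f\cdot\sigma)$. Then $(f_0,E,B)$ solves the non-relativistic Vlasov–Maxwell system, and the spin density obeys

$$\big(\partial_t+v\cdot\nabla_x+(E+v\times B)\cdot\nabla_v\big)\mathbf f=\kappa\,\mathbf f\times B .$$

Thus Larmor precession survives in the limit, while the Stern–Gerlach force and the spin current do not.

**Example 6.3 (Relativistic particles).** In case (R), $\hat v=v/\sqrt{1+|v|^2}$, and the limit is the one-species relativistic Vlasov–Maxwell system. The preprint [OAI26] states that this system has global classical solutions for smooth data with compactly supported density. Granting that result, which is not used elsewhere in this paper, Theorem 5.2 applies to such data on every bounded time interval.

## Appendix A. Existence of finite-energy solutions

Related existence results for pure states were proved in [GNS95, BT09, Kie20]. We include a Galerkin construction for the systems used here.

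**Proposition A.1.** *Fix $\hbar$. Let $A^0\in\dot H^1$ be divergence free, let $\gamma^0$ be a state, and let $E^0\in L^2$ satisfy $\operatorname{div}E^0=\rho[\gamma^0]$. Then there is a finite-energy solution with these data.*

*Proof.* Constants may now depend on $\hbar$. We have $\|A\psi\|_2\lesssim\|A\|_6\|\psi\|_2^{1/2}\|\nabla\psi\|_2^{1/2}$. Hence $\|\omega\psi\|_2\simeq\|\psi\|_{H^1}$ and, by interpolation, $\|\omega^{1/2}\psi\|_2\simeq\|\psi\|_{H^{1/2}}$, uniformly for $A$ bounded in $L^6$.

If in addition $A_l\to A$ in $L^3_{\rm loc}$, then $\Pi_l\psi\to\Pi\psi$ for $\psi\in H^1$. It follows that $\Pi_l^2\to\Pi^2$ in the strong resolvent sense and that $\omega_l\psi\to\omega\psi$.

*Approximation.* Choose increasing finite-dimensional spaces $\mathcal X_l$ of test spinors, with union dense in $H^1$. Choose increasing finite-dimensional spaces $\mathcal Y_l$ of divergence-free test fields, with union dense among the divergence-free fields in $H^2$.

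For $\gamma$ acting on $\mathcal X_l$ and $A\in\mathcal Y_l$, set $V=(-\Delta)^{-1}\rho$, and let $H_l$ be the compression of $H$ to $\mathcal X_l$. We solve

$$i\hbar\dot\gamma=[H_l,\gamma],\qquad \int\big(\ddot A\cdot a+\operatorname{curl}A\cdot\operatorname{curl}a-J\cdot a\big)=0\quad(a\in\mathcal Y_l). \tag{A.1}$$

This is a finite-dimensional Hamiltonian system with Hamiltonian $\mathcal E_\hbar$. In case (R), differentiating $\omega^2=1+\Pi^2$ in the direction $a$ and using $\gamma=\frac12(\omega\Gamma+\Gamma\omega)$ shows that $\operatorname{Tr}_\hbar(\omega\gamma)$ has derivative $-\int a\cdot j[\Gamma]$, as required. The flow preserves the energy and the spectrum of $\gamma$, so it is global.

To choose the data, truncate $\gamma^0$ to finite rank, approximate its eigenfunctions in the form norm, and orthonormalize. Approximate $A^0$ in $\dot H^1$, and approximate $\dot A(0)=-E^0-\nabla V^0$ in $L^2$. The initial energies, and the traces of $\gamma$ and $\gamma^2$, then converge.

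*Compactness.* By Lemma 2.1, $A_l$ is bounded in $\dot H^1$ and $\dot A_l$ in $L^2$. With $\Lambda=(1-\Delta)^{-1/2}$, the operators $\Lambda^{-1/2}\gamma_l\Lambda^{-1/2}$ and $\Lambda^{-1}\Gamma_l\Lambda^{-1}$ are bounded in trace norm. For $\psi,\psi'\in\mathcal X_l$,

$$i\hbar\frac d{dt}\langle\psi,\gamma_l\psi'\rangle=\langle H\psi,\gamma_l\psi'\rangle-\langle\gamma_l\psi,H\psi'\rangle, \tag{A.2}$$

where the right side is read in the form sense and is bounded for fixed $\psi,\psi'$. Along a subsequence, therefore, for every $t$:

- $\gamma_l(t)$ and $\dot A_l(t)$ converge weakly, with weakly continuous limits.
- $A_l(t)$ converges in $L^3_{\rm loc}$.
- $\Gamma_l(t)$ converges weakly to $\Gamma(t)$, by strong resolvent convergence.

For a test function or field $a$, the operators $\Lambda^{1/2}a\Lambda^{1/2}$ and $\Lambda\,a\cdot\Pi_l\,\Lambda$ are compact, and the latter converge in norm. So $\rho_l$ and $J_l$ converge weakly to $\rho$ and $J$, and $V_l\to V$ in $L^2_{\rm loc}$.

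We may now pass to the limit in (A.2), writing the Pauli term through $\sigma\cdot\Pi$, and in the second equation of (A.1). This gives (2.4) and the divergence-free part of Ampère's law. The three inequalities in Definition 2.2 follow from weak lower semicontinuity.

*Charge conservation.* Take the matrix trace of (2.4) and let $X-Y\to0$. The terms containing $V(X)-V(Y)$, $A(X)-A(Y)$ and $\kappa(B(X)-B(Y))$ tend to zero in $L^1_{\rm loc}$ by continuity of translations. Here we use $V,A\in L^6$ and $B\in L^2$, together with $\Psi_\gamma\in L^2\cap L^3$, $\Psi_\Gamma\in H^1$, and $\Psi_\gamma\in H^1$ in case (P).

What remains is $\partial_t\rho+\operatorname{div}J=0$. Since $-\Delta V=\rho$, this is the gradient part of Ampère's law. The other Maxwell equations hold by construction. ∎
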